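\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{microtype,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathbb O}
\newcommand{\Oc}{\check{\mathbb O}}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\lf}{\mathfrak l}
\newcommand{\m}{\mathfrak m}
\newcommand{\tf}{\mathfrak t}
\newcommand{\one}{\mathbf1}
\newcommand{\W}{\mathcal W}
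\newcommand{\N}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bc}{\mathbf c}
\newcommand{\sq}{\mathsf q}
\newcommand{\ff}{\mathsf f}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Specm}{\operatorname{Specm}}
\title[$C_2$-cofinite and quasi-lisse simple $W$-algebras]
{Classification of $C_2$-cofinite and\\ quasi-lisse simple $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple Lie algebra $\g$, every nilpotent element $f\in\g$ and
every noncritical level $k$, we decide whether the simple $W$-algebra
$\W_k(\g,f)$ is $C_2$-cofinite and whether it is quasi-lisse.
Both properties force $k+h^\vee$ to be a positive rational number.
The level and the nilpotent element then determine two two-sided cells of
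an affine Weyl group. We prove that these cells have a greatest lower bound,
and that $\W_k(\g,f)$ is quasi-lisse exactly when this cell is finite.
In that case we compute the associated variety.
The classification includes the levels at which the Drinfeld--Sokolov
reduction of $L_k(\g)$ is zero. For example, at every nonnegative integer
level, $\W_k(\g,f)$ is $C_2$-cofinite if and only if the orbit of $f$ is the
Barbasch--Vogan dual of a distinguished nilpotent orbit.
\end{abstract}

\maketitle

\section{Introduction}

$C_2$-cofiniteness is the finiteness condition behind modular invariance in
both rational and logarithmic conformal field theory \cite{Zhu,Mi}.
For a strongly finitely generated vertex operator algebra it says that the
associated variety is a point. If the associated variety has finitely many
symplectic leaves, the algebra is called quasi-lisse \cite{AK}.
The simple affine $W$-algebras $\W_k(\g,f)$ are a main source of examples
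of both kinds. The problem of deciding which of them are $C_2$-cofinite
grew out of the work of Kac and Wakimoto \cite{KW08}.

Arakawa proved $C_2$-cofiniteness of the exceptional $W$-algebras, which
occur at admissible levels \cite{A15}. Examples at non-admissible levels were
found by Kawasetsu \cite{Kaw} and by Arakawa and Moreau \cite{AM17,AM18}, who
also settled the problem for the minimal nilpotent orbit.
Xie and Yan predicted further families from four-dimensional field theory
\cite{XY}; see also \cite{ACK}. Adamovi\'c and Vukorepa \cite{AV} showed that
one of these algebras, the principal $W$-algebra of type $D_4$ at level
$-38/7$, is $C_2$-cofinite and non-rational. For $f=0$, the quasi-lisse
levels were recently classified by Adamovi\'c, Dai and Sun \cite{ADS}.
Their list confirms a criterion in terms of distinguished nilpotent orbits
which Shan, Yan and Zhao had conjectured in simply-laced types
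\cite{SYZ1,SYZ2}.

In this paper we solve the problem for all $\g$, $f$ and $k\neq-h^\vee$.
The usual method is to apply the Drinfeld--Sokolov functor $H_f$ to the simple
affine vertex algebra $L_k(\g)$. It gives only a sufficient condition unless
$H_f(L_k(\g))$ is known to be simple. More seriously, it gives nothing when
$H_f(L_k(\g))=0$. At a nonnegative integer level this happens for every
$f\neq0$. We therefore work with other quotients of the universal affine
vertex algebra $V^k(\g)$, and we describe them by Kazhdan--Lusztig cells.

\subsection*{Main results}

Put $\kappa=k+h^\vee$, and suppose that $\kappa=p/q$ with $p,q$ coprime
positive integers. The integral Weyl group of the vacuum weight is an affine
Weyl group $W_q$ acting on $\h_\RR$. By Lusztig's bijection, its two-sided
cells correspond to the nilpotent orbits of a simple Lie algebra $\check\g$.
This is the Langlands dual of $\g$ if $q$ is prime to the lacing number, and
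it is $\g$ otherwise. We use two such orbits; the precise definitions are in
Section~\ref{subsec:two-cells}.

The orbit $\Oc_k$ corresponds to the longest element of the stabilizer of
$\rho/\kappa$ in $W_q$. It was introduced in \cite{SYZ1}.
For the second orbit, choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ and put
$x_f=h/2+\epsilon$, where $\epsilon$ is a small generic element of a Cartan
subalgebra of the centralizer of the triple. The orbit $\Oc_f$ corresponds to
the product of the longest elements of the stabilizers of $x_f$ in the finite
Weyl group and in $W_q$. It depends only on $q$ and on the orbit $\OO_f$ of $f$.

Let $\N\subset\g$ be the nilpotent cone and let $S_f=f+\g^e$ be the Slodowy
slice. For a nilpotent orbit $\Oc$ of $\check\g$, put
\[
 \N_q(\Oc)=\{f'\in\N:\ \Oc\leq\Oc_{f'}\},
\]
where $\leq$ is the closure order.

\begin{theorem}\label{thm:main}
Let $\g$ be a simple Lie algebra, let $f\in\g$ be nilpotent, and let
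$\kappa=k+h^\vee\neq0$. If $\kappa\notin\QQ_{>0}$, then $\W_k(\g,f)$ is not
quasi-lisse. If $\kappa=p/q\in\QQ_{>0}$, then there is a greatest orbit $\Oc$
with $\Oc\leq\Oc_k$ and $\Oc\leq\Oc_f$, and the following statements hold.
\begin{enumerate}
\item The nilpotent part of the associated variety is
$X_{\W_k(\g,f)}\cap\N=S_f\cap\N_q(\Oc)$.
\item $\W_k(\g,f)$ is quasi-lisse if and only if $\Oc$ is distinguished.
In this case $X_{\W_k(\g,f)}=S_f\cap\N_q(\Oc)$.
\item $\W_k(\g,f)$ is $C_2$-cofinite if and only if $\Oc$ is distinguished
and $\OO_f$ is a maximal orbit of $\N_q(\Oc)$.
\end{enumerate}
\end{theorem}

The orbit $\Oc_k$ is regular for large $p$, and every $\Oc_f$ is regular for
large $q$. For a given $\g$ the classification is therefore a finite
computation. We carry it out for $D_4$ in Section~\ref{subsec:examples}.
At nonnegative integer levels the answer has a closed form in all types.
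Let $d$ denote Barbasch--Vogan duality, in either direction.

\begin{corollary}\label{cor:integer}
Let $k\in\ZZ_{\geq0}$. Then $\W_k(\g,f)$ is $C_2$-cofinite if and only if
$\OO_f=d(\Oc)$ for a distinguished nilpotent orbit $\Oc$ of the Langlands
dual Lie algebra. It is quasi-lisse if and only if $d(\OO_f)$ is
distinguished, and its associated variety is then
$S_f\cap\overline{d(d(\OO_f))}$.
\end{corollary}

The regular orbit gives the integrable affine vertex algebras. In types $D$
and $E$ the subregular orbit gives minimal $W$-algebras of \cite{AM18}.
Every further distinguished orbit gives another infinite family. In type
$E_8$ there are eleven families in all; see Table~\ref{tab:integer}.

We do not decide here which of the $C_2$-cofinite algebras are rational.
When $\W_k(\g,f)$ is not quasi-lisse, we determine only the nilpotent part of
its associated variety.

\subsection*{Outline of the proof}

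Write $V=V^k(\g)$. In Section~\ref{sec:simple} we show that there is a largest
ideal $I_f\subset V$ with $H_f(V/I_f)\neq0$, that $V/I_f$ has a simple socle
$L_f$, and that
\[
 \W_k(\g,f)\cong H_f(V/I_f)=H_f(L_f).
\]
The main input is the simplicity of Arakawa's equivariant $W$-algebra
\cite{A18}. When $H_f(L_k(\g))\neq0$, this is the simplicity conjecture of
\cite{KRW,KW08}. It was proved for minimal $f$, for principal $f$ and in
type $A$ in \cite{A05,A07,A11}.

The highest weight of a simple ordinary $V$-module $L$ determines a two-sided
cell $\bc(L)$. In Section~\ref{sec:annihilators} we prove that
$\Ann L\subseteq\Ann L_1$ implies $\bc(L)\leq\bc(L_1)$. Following Frenkel and
Malikov \cite{FM}, we compare modules by tensoring with evaluation modules.
We then apply twisting functors, which Arakawa used at admissible levels
\cite{A16}, and restrict to finite-dimensional Levi subalgebras of $\gh$.
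The last step is analogous to the use of parahoric subgroups by Barbasch and
Moy \cite{BM}. A description of the simple highest-weight $L_k(\g)$-modules by
cells was conjectured in \cite{SYZ3}.

In Section~\ref{sec:nonvanishing} we prove that
\[
 H_f(L)\neq0\quad\Longleftrightarrow\quad\bc(L)\leq\bc_f,
\]
where $\bc_f$ is the cell of $\Oc_f$. It follows that $\bc(L_f)$ is the cell of
the orbit $\Oc$ in Theorem~\ref{thm:main}.

If this cell is infinite, twisting functors produce infinitely many simple
ordinary $\W_k(\g,f)$-modules. Conversely, a non-nilpotent point of the
associated variety produces infinitely many simple modules in this cell.
They come from parabolic Wakimoto modules; see Section~\ref{sec:wakimoto}.
Wakimoto modules were used in this way in \cite{ADS}, for semisimple points
and for the maximal ideal of $V$. We need arbitrary points and ideals, and we
give a different argument. The proof is completed in Section~\ref{sec:proof}.
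It is uniform in the type and does not use the classification in \cite{ADS}.

\section{Preliminaries}\label{sec:prelim}

Let $\g$ be a simple complex Lie algebra with Cartan subalgebra $\h$, root
system $\Phi$, weight lattice $P$, Weyl group $W$ and simply connected group
$G$. We identify $\g$ with $\g^*$ by the invariant form for which long roots
have squared length two. Throughout, $\kappa=k+h^\vee\neq0$ and $V=V^k(\g)$.
By the Sugawara construction, the ideals of $V$ are its $\gh$-submodules.
For dominant $\lambda\in P$, let $E_\lambda$ be the simple $\g$-module and
$V_\lambda$ the Weyl module of level $k$. Its lowest conformal weight is
$\Delta_\lambda=(\lambda\mid\lambda+2\rho)/2\kappa$.

For a vertex algebra $U$ we put $R_U=U/C_2(U)$ and $X_U=\Specm R_U$.
By \cite[Section~4.5]{LL} and skew-symmetry, the ideal generated by a subset
$S\subseteq U$ is
\begin{equation}\label{eq:ideal}
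 \operatorname{span}\{a_{(n)}b:\ a\in S,\ b\in U,\ n\in\ZZ\}.
\end{equation}
A module is ordinary if $L(0)$ is diagonalizable, with finite-dimensional
eigenspaces and with spectrum in finitely many sets $c+\ZZ_{\geq0}$.
Its contragredient is denoted by $M'$. For a $V$-module $M$, let $\Ann M$ be
the ideal of all $a\in V$ with $Y_M(a,z)=0$. Let $M^\vee$ be the twist of $M'$
by the Chevalley involution $\vartheta$ of $\g$. Then $V^\vee\cong V'$, and
$L^\vee\cong L$ for every simple ordinary module $L$.

\subsection{Drinfeld--Sokolov reduction}

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, possibly zero, and let
$\g^\natural$ be its centralizer. We may assume that $\h$ contains $h$ and a
Cartan subalgebra $\tf$ of $\g^\natural$. The element $f$ is distinguished, and
hence even, in the Levi subalgebra $\lf=\g^{\tf}$ \cite[Chapter~8]{CM}.

Let $H_f$ be the reduction functor for the Dynkin grading \cite{KRW}.
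The algebra $\W^k=H_f(V)$ is $\frac12\ZZ_{\geq0}$-graded and strongly finitely
generated, with $\W^k_0=\CC\one$ and $\W^k_1\cong\g^\natural$ \cite{KW04}.
Its simple quotient is $\W_k=\W_k(\g,f)$. Let $KL_k$ be the category of graded
smooth $\gh$-modules of level $k$ on which $\g[t]$ acts locally finitely.
For finitely generated $M\in KL_k$, let $X_M\subseteq\g$ be the support of the
$S(\g)$-module $M/t^{-2}\g[t^{-1}]M$. It is a closed $G$-stable cone.

\begin{theorem}[{\cite[Section~4]{A15}}]\label{thm:arakawa}
The functor $H_f$ is exact on $KL_k$ and commutes with increasing unions.
For finitely generated $M\in KL_k$,
\[
 H_f(M)\neq0\iff f\in X_M\iff X_M\cap S_f\neq\emptyset.
\]
For an ideal $I\subseteq V$ we have $X_{H_f(V/I)}=X_{V/I}\cap S_f$.
\end{theorem}

The symplectic leaves of $S_f$ are the components of its intersections with
adjoint orbits. Since associated varieties are stable under the contracting
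$\CC^\times$-action, a quotient of $\W^k$ is quasi-lisse if and only if its
associated variety lies in $\N$. A nonzero quotient is $C_2$-cofinite if and
only if this variety is $\{f\}$.

Let $\epsilon\in\tf\cap\h_\RR$ be so small that $L(0)-\epsilon$ is positive on
the strong generators of $\W^k$, and put $\ch_\epsilon=\tr\sq^{L(0)-\epsilon}$.
The character formula of \cite{KRW,KW04} gives
\begin{equation}\label{eq:weyl-character}
 \ch_\epsilon H_f(V_\lambda)
 =\sq^{\Delta_\lambda}\,\tr_{E_\lambda}\bigl(\sq^{-h/2-\epsilon}\bigr)\,
 \ch_\epsilon\W^k .
\end{equation}

\begin{lemma}\label{lem:finite}
Let $\kappa>0$. For every $m$ there is an $n$ with the following property.
If $M$ is ordinary with conformal weights at least $n$, then the eigenvalues of
$L(0)-\epsilon$ on $H_f(M)$ are at least $m$. Consequently, if $M$ is ordinary
and $\ch M=\sum_\lambda a_\lambda\ch V_\lambda$, then
\[
 \ch_\epsilon H_f(M)=\sum_{L\text{ simple}}[M:L]\ch_\epsilon H_f(L)
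 =\sum_\lambda a_\lambda\ch_\epsilon H_f(V_\lambda).
\]
\end{lemma}

\begin{proof}
A module as in the first assertion has an exhaustive increasing filtration by
quotients of modules $V_\lambda$ with $\Delta_\lambda\geq n$.
By \eqref{eq:weyl-character}, the eigenvalues on $H_f(V_\lambda)$ are at least
$\Delta_\lambda-|\lambda|\,|h/2+\epsilon|$, which tends to infinity with
$\Delta_\lambda$. For any $n$, every ordinary module has a finite filtration
whose quotients are simple or have conformal weights at least $n$.
The formulas now follow from exactness.
\end{proof}

\subsection{Affine Weyl groups and cells}

In the rest of this section $\kappa=p/q\in\QQ_{>0}$.
We regard a real root $\alpha+n\delta$ as the affine function $\alpha+n$ on
$\h_\RR$. The affine Weyl group $\widehat W$ acts on $\h_\RR$, with fundamental
alcove $A$ and simple reflections $s_i$. Call $\alpha+n\delta$ integral if
$2n\kappa/(\alpha\mid\alpha)\in\ZZ$, and let $W_q\subseteq\widehat W$ be
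generated by the reflections in integral roots. Then $W_q$ is the semidirect
product of $W$ with $q$ times the coroot lattice if $q$ is prime to the lacing
number, and with $q$ times the root lattice otherwise. Its Coxeter generators
are the reflections in the walls of its alcove $A_q\supseteq A$.

Let $C_w=\sum_zP_{z,w}(1)\,z$ be the Kazhdan--Lusztig basis of $\CC W_q$.
Its structure constants are nonnegative. Let $D_w:\CC W_q\to\CC$ be the
coefficient of $C_w$. We write $w\leq_Lz$, $w\leq_Rz$ or $w\leq_{LR}z$ if $C_w$
occurs in some $C_aC_z$, $C_zC_b$ or $C_aC_zC_b$, respectively.
Thus $\{1\}$ is the greatest two-sided cell. If $w\leq_Lz$, then every right
descent of $z$ is a right descent of $w$, and symmetrically for $\leq_R$.

For a standard parabolic subgroup $W_J$, write $w=w_Jw^J$ with $w_J\in W_J$ and
$w^J$ shortest in $W_Jw$. Then $w\leq_Rw_J$, and by \cite{Ge}
\begin{equation}\label{eq:geck}
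 w\leq_Rz\quad\Longrightarrow\quad w_J\leq_Rz_J\ \text{ in }W_J.
\end{equation}

We use the following results of Lusztig \cite[Theorems~4.8, 6.7 and 8.1]{Lu89}.
The two-sided cells of $W_q$ are in bijection with the nilpotent orbits of
$\check\g$. A cell is finite if and only if its orbit is distinguished.
Every two-sided cell meets a finite standard parabolic subgroup $W_J$.
If it contains the cell of $W_J$ with special representation $\tau$, then the
Springer representation of its orbit is the truncated induction
$j_{W_J}^W\tau$. Here the trivial representation belongs to the cell $\{1\}$ and
to the regular orbit. The bijection is an isomorphism of posets by
Bezrukavnikov \cite[Theorem~4]{Bez}.

The next lemma collects standard consequences of \cite{Lu87,LX}.

\begin{lemma}\label{lem:cells}
Let $w,u\in W_q$.
\begin{enumerate}
\item If $w\leq_{LR}u$, there is a $z$ with $z\sim_Lw$ and $z\leq_Ru$.
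\item The left cell of $w$ contains an element $z$ which is shortest in $Wz$.
\item If the two-sided cell of $w$ is infinite, there are infinitely many $z$
with $z\sim_Lw$ and $z\sim_Rw$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $C_w$ occurs in $C_aC_uC_b$. It also occurs in $C_wC_v$, where
$v\sim_Lw$ is the distinguished involution. By positivity it occurs in
$C_aC_u(C_bC_v)$. Hence there are $z_1\leq_Lv$ and $z$ such that $C_z$ occurs in
$C_uC_{z_1}$ and $C_w$ occurs in $C_aC_z$. Then $z\leq_Ru$ and
$w\leq_Lz\leq_Lz_1\leq_Lw$.

(2) If $w\sim_{LR}u$ in (1), then $z\sim_Ru$ by \cite[Corollary~1.9]{Lu87}.
Thus a left and a right cell in the same two-sided cell intersect.
By \cite{LX}, every two-sided cell contains a right cell of elements $z$ which
are shortest in $Wz$.

(3) There are finitely many one-sided cells \cite[Theorem~2.2]{Lu87}.
So the two-sided cell contains a left cell $\Gamma$ and a right cell $\Gamma'$
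with infinite intersection. Choose $a\sim_Rw$ and $b\sim_Lw$ with
$a^{-1}\in\Gamma'$ and $b^{-1}\in\Gamma$. For $v\in\Gamma\cap\Gamma'$, the
product $t_at_vt_b$ in the asymptotic ring is nonzero. If $t_z$ occurs in it,
then $z\sim_Lw$, $z\sim_Rw$, and $t_v$ occurs in the finite sum
$t_{a^{-1}}t_zt_{b^{-1}}$. Hence infinitely many $z$ arise.
\end{proof}

\subsection{Highest-weight modules}\label{subsec:O}

For $\zeta\in\h_\RR$, let $M(\zeta)$ and $L(\zeta)$ be the Verma module and the
simple module of level $k$ with highest $\h$-weight $\kappa\zeta-\rho$.
The degree derivation $\partial$ acts on them as $-L(0)$. The dot action of
$\widehat W$ on highest weights then becomes its affine action on $\zeta$.

Every $\zeta\in\kappa^{-1}P$ can be written uniquely as $\zeta=w\xi$, where
$\xi$ lies in the finite set $\overline{A_q}\cap\kappa^{-1}P$ and $w\in W_q$ is
longest in its coset modulo the stabilizer of $\xi$. We call $w$ the
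\emph{label} of $\zeta$, and we say that $w$ is a label for $\xi$.
If $z$ is a label for $\xi$ and $w\leq_Lz$, then so is $w$.
Unless stated otherwise, $w$ is a label whenever we write $L(w\xi)$.
We let $\bc(L(w\xi))$ be the two-sided cell of $w$. The simple ordinary
$V$-modules are the $L(w\xi)$ with $w$ shortest in $Ww$.

Put $\Y=\{y\in\widehat W:y^{-1}A\subseteq A_q\}$. For $y\in\Y$, the highest
weight of $L(y\xi)$ is dominant for its integral Weyl group $yW_qy^{-1}$, and
conjugation by $y$ preserves Coxeter generators. The theorem of Kashiwara and
Tanisaki \cite[Theorem~1.1]{KT} therefore reads
\begin{equation}\label{eq:KT}
 \ch L(yw\xi)=\sum_{z\in W_q}D_w(z)\ch M(yz\xi).
\end{equation}
If $w$ is not a label for $\xi$, the right-hand side is zero. Indeed, $ws>w$ for
some generator $s$ fixing $\xi$, and $D_w$ vanishes on $\CC W_q\,(1+s)$.

Let $\cO_y$ be the category of modules in $\cO$ whose simple subquotients have
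the form $L(y\zeta)$ with $\zeta\in\kappa^{-1}P$. Ordinary modules lie in
$\cO_1$. For $\eta\in\overline A$, call the eigenvalues of $-\partial-\eta$ the
$\eta$-degrees. The lowest $\eta$-degree of $L(\zeta)$ is
$\frac\kappa2|\zeta-\eta|^2$ plus a constant. Hence only finitely many simple
objects of $\cO_y$ have an $\eta$-degree below a given bound. It follows that
\begin{equation}\label{eq:filtration}
\parbox{0.8\textwidth}{for every $n$, each $M\in\cO_y$ has a finite filtration
whose quotients are simple or have all $\eta$-degrees greater than $n$.}
\end{equation}

\subsection{The cells \texorpdfstring{$\bc_k$ and $\bc_f$}{ck and cf}}
\label{subsec:two-cells}

Let $\xi_0\in\overline{A_q}$ be the point conjugate to $\rho/\kappa$ under $W_q$.
Let $u_k$ be the longest element of its stabilizer. We denote the two-sided cell
of $u_k$ by $\bc_k$ and the corresponding orbit by $\Oc_k$.

Fix a small $\epsilon\in\tf\cap\h_\RR$ such that $x_f=h/2+\epsilon$ satisfies
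$\alpha(x_f)\in\ZZ$ exactly for the roots $\alpha$ of $\lf$.
Let $W(x_f)$ be the stabilizer of $x_f$ in $W_q$. Choose a $\widehat W$-alcove $B$
whose closure contains an initial piece of the segment from $x_f$ to $0$, and
choose $g\in W_q$ with $gB\subseteq A_q$. Then
\[
 gW(x_f)g^{-1}=W_J,\qquad g\bigl(W(x_f)\cap W\bigr)g^{-1}=W_{J_0}
\]
are finite standard parabolic subgroups. Put
\[
 u_f=w_0(J_0)\,w_0(J),
\]
where $w_0(\cdot)$ denotes the longest element. We denote the two-sided cell of
$u_f$ by $\bc_f$ and the corresponding orbit by $\Oc_f$.

The polynomial
\[
 \pi=\prod_{\alpha\in\Phi_+,\ \alpha(x_f)=0}\alpha
\]
generates an irreducible Macdonald representation $\sigma_f$ of
$W(x_f)\cong W_J$. It is the special representation of the cell of $w_0(J_0)$.
Multiplication by $w_0(J)$ tensors cell representations with the sign, and so
does the passage to our positive basis $C_w$ \cite[Chapters~4 and~5]{Lu84}.
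Hence $\sigma_f$ occurs in the span of the $C_z$ with $z\in W_J$ and
$z\leq_{LR}u_f$. This span is a two-sided ideal of $\CC W_J$. After conjugation
by $g$ we obtain that
\begin{equation}\label{eq:isotypic}
\parbox{0.8\textwidth}{the two-sided ideal
$\operatorname{span}\{C_z:z\leq_{LR}u_f\}$ of $\CC W_q$ contains the
$\sigma_f$-isotypic component of $\CC W(x_f)$.}
\end{equation}
Let $\tau_f$ be the special representation in the family of
$\sigma_f\otimes\sgn$. Then
\begin{equation}\label{eq:springer}
 \text{the Springer representation of }\Oc_f\text{ is }j_{W(x_f)}^W\tau_f .
\end{equation}
In particular, $\bc_f$ does not depend on the choices made.

\section{The simple \texorpdfstring{$W$}{W}-algebra as a reduction}
\label{sec:simple}

In this section we realize $\W_k$ as the reduction of a quotient of $V$.
If $\kappa\notin\QQ_{>0}$, then $V$ is simple by \cite[Theorem~0.2.1]{GK}.

We use the algebra $\mathcal D$ of chiral differential operators on $G$ at level
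$k$. It is $\ZZ_{\geq0}$-graded with $\mathcal D_0=\CC[G]$, it contains $V$, and
it belongs to $KL_k$. The vertex algebras $\mathcal D$ and $H_f(\mathcal D)$ are
strict chiral quantizations of the smooth symplectic varieties $T^*G$ and
$G\times S_f$. Both are therefore simple
\cite[Theorem~2.2 and Sections~5--6]{A18}.

\begin{proposition}\label{prop:dual}
Every nonzero $\W^k$-submodule of $N=H_f(V')$ has a nonzero component of
conformal weight zero.
\end{proposition}

\begin{proof}
We show that $N'\cong\W^k$ by a grading-preserving isomorphism.
Then $N'$ is generated in weight zero, which is the assertion.

Let $Q$ be the reductive group of automorphisms of $\g$ fixing $e,h,f$.
It acts on $\W^k$ and on $N$, and it commutes with the Virasoro operators.
Let $V=V^0\supseteq V^1\supseteq\cdots$ be the Jantzen filtration obtained by
varying the level. Its intersection is zero, and each $V^i/V^{i+1}$ has a
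nondegenerate invariant bilinear form which is preserved by $Q$.
Hence $V'$ has an exhaustive increasing filtration with the same
$Q$-equivariant quotients. In each conformal weight, $H_f(V^i)$ vanishes for
large $i$. This follows from Lemma~\ref{lem:finite} if $\kappa\in\QQ_{>0}$, and
from $V^1=0$ otherwise. Thus
\begin{equation}\label{eq:same-character}
 N_\Delta\cong\W^k_\Delta\quad\text{as $Q$-modules, for all }\Delta.
\end{equation}

The involution $\vartheta$ acts as $-1$ on $\h$ and preserves $\lf$.
It sends $(e,h,f)$ to a triple in $\lf$ with neutral element $-h$.
By Mal'cev's theorem, this triple is conjugate to $(e,h,f)$ under the Levi
subgroup of $\lf$. So some element of $Q$ acts as $-1$ on $\tf$.
Since the center of $\g^\natural$ lies in $\tf$, we get $(\g^\natural)^Q=0$.
By \eqref{eq:same-character}, the $Q$-map $L(1):N_1\to N_0$ is zero.
A nonzero vector $\phi\in N'_0$ therefore satisfies $L(-1)\phi=0$.
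By \cite[Section~4.7]{LL}, there is a homomorphism
\[
 \iota:\W^k\longrightarrow N',\qquad\one\longmapsto\phi.
\]
In view of \eqref{eq:same-character}, it suffices to prove that $\iota$ is
injective.

Let $\mu$ be the invariant integral on $\mathcal D_0=\CC[G]$, regarded as an
element of the graded dual $\mathcal D'$. It is killed by $\g[t]$, so it
defines a homomorphism $V\to\mathcal D'$. The kernel is an ideal whose modes kill
$\mu$. This ideal is stable under $L(0)$ and $L(1)$. The formula for the
contragredient action then gives $\mu(a_{(n)}\mathcal D)=0$ for all $a$ in the
kernel and all $n$. By \eqref{eq:ideal} and the simplicity of $\mathcal D$, the
kernel is zero. The transposed map $\mathcal D\to V'$ is thus surjective.

By exactness, $\W^k$ is a subalgebra of $H_f(\mathcal D)$, and $N$ is a quotient of
$H_f(\mathcal D)$ as a $\W^k$-module. Let $0\neq a\in\W^k$.
Since $H_f(\mathcal D)$ is simple, \eqref{eq:ideal} shows that the spaces
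$a_{(n)}N$ span $N$. As before, $a\in\ker\iota$ would give
$\phi(a_{(n)}N)=0$ for all $n$. Hence $\ker\iota=0$.
\end{proof}

\begin{theorem}\label{thm:simple}
There is a largest ideal $I_f\subset V$ with $H_f(V/I_f)\neq0$.
The module $V/I_f$ has a unique simple submodule $L_f$. Moreover,
\[
 \Ann L_f=I_f,\qquad H_f(L_f)=H_f(V/I_f)\cong\W_k .
\]
\end{theorem}

\begin{proof}
If $\kappa\notin\QQ_{>0}$, then $V\cong V'$ is simple, and the theorem follows
from Proposition~\ref{prop:dual}. Let $\kappa\in\QQ_{>0}$.
Since $\dim\W^k_0=1$, Lemma~\ref{lem:finite} shows that exactly one simple
subquotient $L_f$ of $V$ has $H_f(L_f)_0\neq0$, and that $[V:L_f]=1$.
An ideal $I$ satisfies $H_f(V/I)\neq0$ if and only if $H_f(I)_0=0$, that is,
$[I:L_f]=0$. The sum $I_f$ of all such ideals has the same property.

Put $\overline V=V/I_f$. Every nonzero submodule of $\overline V$ has $L_f$ as a
subquotient. It is therefore nonzero in the lowest conformal weight $n$ of $L_f$.
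Choose a nonzero submodule $S$ with $\dim S_n$ minimal, and replace it by the
submodule generated by $S_n$. Then $S$ is simple, so $S\cong L_f$.
It is the only simple submodule, because $[\overline V:L_f]=1$.
By the maximality of $I_f$ we have $H_f(\overline V/S)=0$, and hence
$H_f(L_f)=H_f(\overline V)$.

The ideal $\Ann L_f$ contains $I_f$. The algebra $H_f(V/\Ann L_f)$ is nonzero,
since $H_f(L_f)$ is a nonzero module over it. Thus $\Ann L_f=I_f$.

Finally, $\overline V^\vee$ is a submodule of $V^\vee\cong V'$. It maps onto
$S^\vee\cong L_f$ with kernel $(\overline V/S)^\vee$. This kernel has the same
simple subquotients as $\overline V/S$, so $H_f$ kills it. Hence
$H_f(\overline V)\cong H_f(\overline V^\vee)$ embeds in $H_f(V')$.
By Proposition~\ref{prop:dual}, every nonzero ideal of $H_f(\overline V)$ contains
the vacuum.
\end{proof}

\section{Annihilators and two-sided cells}\label{sec:annihilators}

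In this section we show that the annihilator of a simple ordinary module controls
its two-sided cell. From now on $\kappa=p/q\in\QQ_{>0}$.

\subsection{Twisting functors}

Let $\mathsf e_i,\ff_i$ be the Chevalley generators of $\gh$. For a $\gh$-module
$M$, let $M[\ff_i^{-1}]$ be its Ore localization. Let $T_iM$ be the cokernel of
$M\to M[\ff_i^{-1}]$, twisted by the automorphism
$\exp(\ad\ff_i)\exp(-\ad\mathsf e_i)\exp(\ad\ff_i)$.
This is Arkhipov's twisting functor; see \cite{AS}. Let $\Gamma_iM$ be the
$\ff_i$-torsion submodule. If $M\in\cO$, it is integrable for
$\mathsf e_i,\ff_i$, and hence isomorphic to its twist.
An exact sequence $0\to M_1\to M\to M_2\to0$ in $\cO$ gives an exact sequence
\begin{equation}\label{eq:snake}
 \Gamma_iM_2\longrightarrow T_iM_1\longrightarrow T_iM\longrightarrow
 T_iM_2\longrightarrow0.
\end{equation}

For $y\in\Y$, either $s_iy\in\Y$, or $y^{-1}s_iy$ is a Coxeter generator of $W_q$.
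Every generator arises in the second way. Any two elements of $\Y$ are joined by
steps of the first kind, since $A_q$ is convex.

\begin{lemma}\label{lem:twist}
Let $y\in\Y$ and $M\in\cO_y$.
\begin{enumerate}
\item We have $\Ann M\subseteq\Ann T_iM$. Every simple subquotient of $T_iM$ is a
subquotient of $T_iL$ for some simple subquotient $L$ of $M$.
\item If $s_iy\in\Y$, then $\Gamma_iM=0$, $T_iM\in\cO_{s_iy}$ and
$T_iL(yw\xi)\cong L(s_iyw\xi)$.
\item If $s=y^{-1}s_iy$ is a generator of $W_q$, then $T_iM\in\cO_y$.
The simple subquotients of $T_iL(yw\xi)$ are the $L(yz\xi)$ such that $z$ is a
label for $\xi$ and $C_w$ occurs in $C_sC_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The span of the modes of the ideal $\Ann M$ is stable under $\ad\gh$, and
$\ad\mathsf e_i$, $\ad\ff_i$ are locally nilpotent on it. So it is stable under
the twisting automorphism. For such a mode $a$ and $v\in M[\ff_i^{-1}]$,
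\[
 \ff_i^{\,n}av=\sum_j\binom nj(\ad\ff_i)^j(a)\,\ff_i^{\,n-j}v=0\qquad(n\gg0).
\]
The same formula, with $a$ a high mode of a current, shows that $M[\ff_i^{-1}]$ is
smooth. This proves the first assertion. The functor $T_i$ preserves
$\eta$-degrees for $\eta$ on the $i$th wall of $A$. So the second assertion follows
from \eqref{eq:filtration} and right exactness.

Let $L=L(yw\xi)$. The operator $\ff_i$ is locally nilpotent on $L$ exactly when we
are in case (3) and $sw>w$. Then $T_iL=0$, and $C_w$ occurs in no $C_sC_z$.
Otherwise $L$ is free over $\CC[\ff_i]$. If $\ch L=\varphi/(1-e^{-\alpha_i})$, then
$\ch T_iL=e^{-\alpha_i}s_i(\varphi)/(1-e^{-\alpha_i})$. Hence $\ch T_iL$ is obtained
from \eqref{eq:KT} by replacing each $M(\zeta)$ by $M(s_i\zeta)$.
In case (2) the result is $\ch L(s_iyw\xi)$. In case (3) it is
\[
 \sum_{v\in W_q}D_w(sv)\ch M(yv\xi)
 =\sum_{z\text{ a label}}D_w(sC_z)\ch L(yz\xi).
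\]
The coefficient is $D_w(C_sC_z)$ for $z\neq w$, and it is $1$ for $z=w$.
\end{proof}

Thus a composite $T$ of twisting functors sends $\cO_1$ to $\cO_y$, where
$y=y(T)\in\Y$ depends only on the sequence of functors.

\begin{proposition}\label{prop:left-order}
Let $M\in\cO_1$.
\begin{enumerate}
\item Every simple subquotient of $TM$ has the form $L(y(T)z\xi)$, where
$w\leq_Lz$ for some subquotient $L(w\xi)$ of $M$.
\item Let $L(w\xi)$ be a subquotient of $M$, let $z\sim_Lw$, and let $y\in\Y$.
Then $L(yz\xi)$ is a subquotient of $TM$ for some $T$ with $y(T)=y$.
In particular, it is killed by $\Ann M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:twist}. For (2), let $L$ be a simple
subquotient of $N\in\cO_y$, and let $L_1$ be a simple subquotient of $T_iL$.
By \eqref{eq:snake}, $L_1$ is a subquotient of $T_iN$ in case (2) of the lemma.
In case (3) it is a subquotient of $T_iN$ or of $N$, and both lie in $\cO_y$.
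Choose a chain $w=z_0,z_1,\ldots,z_m=z$ such that each $C_{z_j}$ occurs in
$C_sC_{z_{j+1}}$ for some generator $s$. All $z_j$ are labels for $\xi$.
For each $j$, move by steps of type (2) to an element of $\Y$ at which $s$ is
available, and then make a step of type (3). At the end, move to $y$.
\end{proof}

\subsection{Restriction to Levi subalgebras}

Let $\eta\in\overline A$. Let $\m_\eta\subset\gh$ be spanned by $\h$, the center of
$\gh$, and the root spaces of the real roots vanishing at $\eta$.
Setting $t=1$ identifies its quotient by the center of $\gh$ with the reductive Lie
algebra
\[
 \g_\eta=\h\oplus\bigoplus_{\alpha(\eta)\in\ZZ}\g_\alpha\subseteq\g .
\]
The space $L_\eta(\zeta)$ of lowest $\eta$-degree in $L(\zeta)$ is a simple
highest-weight $\m_\eta$-module.

Let $y\in\Y$, and let $W_J$ be the stabilizer of $y^{-1}\eta\in\overline{A_q}$ in
$W_q$. Let $\zeta,\zeta'\in\kappa^{-1}P$ have labels $w,w'$. The integral Weyl group
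of $L_\eta(y\zeta)$ is $yW_Jy^{-1}$. The element $w_J$ is the longest element of $W_J$
which sends a $J$-dominant point to $\zeta$. The description of the right preorder by
tensor products \cite{Vo}, \cite[Chapters~7 and~16]{Ja} says that
\begin{equation}\label{eq:tensor}
\parbox{0.8\textwidth}{$L_\eta(y\zeta')$ is a subquotient of
$L_\eta(y\zeta)\otimes F$ for some finite-dimensional $\m_\eta$-module $F$ if and
only if $w_J\leq_Rw'_J$ in $W_J$.}
\end{equation}
Indeed, on characters, tensoring with $F$ is given by right multiplications in
$\CC W_J$. The converse is obtained from translation and wall-crossing functors.

\begin{lemma}\label{lem:zhu}
Suppose that $L(\zeta)$ is killed by an ideal $I\subseteq V$. Then the associated
variety in $\g_\eta$ of the annihilator of $L_\eta(\zeta)$ is contained in $X_{V/I}$.
\end{lemma}

\begin{proof}
This is the usual comparison of $R_V=S(\g)$ with a twisted Zhu algebra.
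Let $a\in I$ have conformal weight $n$ and $\h$-weight $\gamma$, and let
$\bar a\in S^n(\g)$ be its class. If $\gamma(\eta)\notin\ZZ$, then $\bar a$ vanishes
on $\g_\eta$. Otherwise $a$ has a mode $o(a)$ of $\eta$-degree zero.
A PBW monomial of length $r\leq n$ in $a$ contributes a sum of normally ordered
products of $r$ current modes. Only finitely many of them act nontrivially on
$L_\eta(\zeta)$. After reordering, a product with a factor of nonzero $\eta$-degree
acts there as an element of $U(\m_\eta)$ of filtration degree less than $r$.
Hence $o(a)$ acts as an element of filtration degree at most $n$ with symbol
$\bar a|_{\g_\eta}$. This element kills $L_\eta(\zeta)$.
\end{proof}

\subsection{Evaluation modules}

We regard a finite-dimensional $\g$-module $E$ as a $\gh$-module of level zero by
evaluation at $t=1$. For $N\in\cO$, let $\overline N$ be the product of its weight
spaces. Write
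\[
 N\prec M
\]
if there is a $\gh$-homomorphism $M\otimes E\to\overline N$ with dense image, for
some $E$. Density means that no nonzero element of the restricted dual of $N$ vanishes
on the image.

\begin{lemma}\label{lem:prec}
Let $L$ be a simple ordinary module. Then $L\prec V/I$ for every ideal
$I\subseteq\Ann L$, and $(V/\Ann L)^\vee\prec L$.
\end{lemma}

\begin{proof}
Let $E$ be the lowest conformal-weight space of $L$. For $v\in E$ and $a\in V/I$, put
$\Psi(v)a=e^{L(-1)}Y_L(a,-1)v\in\overline L$. This is the skew-symmetry intertwining
operator evaluated at $1$, so
\begin{equation}\label{eq:primary}
 [b(n),\Psi(v)]=\Psi(bv)\qquad(b\in\g,\ n\in\ZZ).
\end{equation}
Thus $a\otimes v\mapsto\Psi(v)a$ is a nonzero homomorphism. Its image is dense because
$L$ is simple.

Now let $I=\Ann L$. By \eqref{eq:primary}, the pairing $\langle v',\Psi(v)a\rangle$
defines a homomorphism $L'\otimes E\to\overline{(V/I)'}$. The annihilator of its image
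is the ideal of all $a\in V/I$ with $\Psi(E)a=0$. The modes of this ideal kill $E$, and
hence they kill $L$. So the ideal is zero and $(V/I)'\prec L'$.
Twisting by $\vartheta$ gives the second assertion.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $M$ and $N$ be ordinary modules with $N\prec M$.
\begin{enumerate}
\item For every simple subquotient $L_1$ of $N$ there is a simple subquotient $L$ of
$M$ with $\bc(L)\leq\bc(L_1)$.
\item If $M$ is finitely generated, then so is $N$, and $X_N\subseteq X_M$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We first show that twisting functors preserve the relation $\prec$ on each $\cO_y$.
Since $\ff_i$ is nilpotent on $E$, we have
$(M\otimes E)[\ff_i^{-1}]\cong M[\ff_i^{-1}]\otimes E$. The twist of $E$ is isomorphic
to $E$, so $T_i(M\otimes E)\cong T_iM\otimes E$. The operator $\ff_i$ is invertible on
$\overline{N[\ff_i^{-1}]}$. The given map therefore extends to
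\[
 (M\otimes E)[\ff_i^{-1}]\longrightarrow\overline{N[\ff_i^{-1}]}.
\]
Suppose that a restricted functional $\phi$ kills the image. By density, every
$\phi\circ\ff_i^{-n}$ vanishes on $N$, so $\phi=0$. Passing to cokernels gives
$T_iN\prec T_iM$.

Write $L_1=L(w'\xi')$. Choose a finite standard parabolic subgroup $W_J$ and an element
$u\in W_J$ with $u\sim_{LR}w'$. Choose $y\in\Y$ and $\eta\in\overline A$ such that $W_J$
is the stabilizer of $y^{-1}\eta$. By Lemma~\ref{lem:cells}(1), there is a
$z'\sim_Lw'$ with $z'\leq_Ru$. Then $z'_J\leq_Ru$ by \eqref{eq:geck}.
By Proposition~\ref{prop:left-order}(2), $L(yz'\xi')$ is a subquotient of $TN$ for some
$T$ with $y(T)=y$.

We have $TN\prec TM$. Within a fixed $\eta$-degree, the $\h$-weight determines the
weight. By density, each homogeneous component of $TN$ for the $\eta$-degree is
therefore an $\m_\eta$-quotient of $TM\otimes E$. So $L_\eta(yz'\xi')$ is a subquotient
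of $(TM)^{\leq n}\otimes E$ for some $n$, where the superscript bounds the
$\eta$-degree. By \eqref{eq:filtration}, it is a subquotient of
$L(yz\xi)^{\leq n}\otimes E$ for some subquotient $L(yz\xi)$ of $TM$. By the PBW theorem,
$L(yz\xi)^{\leq n}$ is a quotient of the tensor product of $L_\eta(yz\xi)$ with a
finite-dimensional $\m_\eta$-module. Now \eqref{eq:tensor} gives $z_J\leq_Rz'_J$.
By Proposition~\ref{prop:left-order}(1), $M$ has a subquotient $L(w\xi)$ with
\[
 w\leq_Lz\leq_Rz_J\leq_Rz'_J\leq_Ru\sim_{LR}w'.
\]

(2) Put $\mathfrak n_j=t^{-j}\g[t^{-1}]$ and
$Z_j=(M\otimes E)/\mathfrak n_j(M\otimes E)$ for $j=1,2$. Filter these spaces by the
conformal weight in $M$. Then $\operatorname{gr}Z_j$ is a quotient of
$(M/\mathfrak n_jM)\otimes E$. Thus $Z_1$ is finite-dimensional and $Z_2$ is a finitely
generated $S(\g)$-module. The leading terms of the annihilator of $Z_2$ cut out the
support of $\operatorname{gr}Z_2$, which lies in $X_M$.

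By density, the graded dual of $N/\mathfrak n_jN$ embeds in $Z_j^*$.
For $j=1$ this shows that $N$ is finitely generated. For $j=2$ it shows that the
annihilator of $Z_2$ kills $N/\mathfrak n_2N$. This module is graded, so the leading terms
kill it as well. Hence $X_N\subseteq X_M$.
\end{proof}

\begin{theorem}\label{thm:annihilator}
Let $L$ be a simple ordinary $V$-module and put $I=\Ann L$.
\begin{enumerate}
\item Every simple ordinary $V/I$-module $L_1$ satisfies $\bc(L)\leq\bc(L_1)$.
\item For every nilpotent $f$, we have $H_f(L)\neq0$ if and only if $f\in X_{V/I}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The modules $V/I$ and $(V/I)^\vee$ have the same simple subquotients.
Part (1) follows by applying Proposition~\ref{prop:compare}(1) to $L_1\prec V/I$ and to
$(V/I)^\vee\prec L$. If $H_f(L)=0$, then $H_f((V/I)^\vee)=0$ by
Proposition~\ref{prop:compare}(2), and hence $H_f(V/I)=0$ by Lemma~\ref{lem:finite}.
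The converse holds because $H_f(L)$ is a module over $H_f(V/I)$.
\end{proof}

\section{Reduction of simple ordinary modules}\label{sec:nonvanishing}

We now determine which simple ordinary modules have a nonzero reduction.
We use the notation of Section~\ref{subsec:two-cells}.

\begin{theorem}\label{thm:nonvanishing}
A simple ordinary $V$-module $L$ satisfies $H_f(L)\neq0$ if and only if
$\bc(L)\leq\bc_f$.
\end{theorem}

\begin{proof}
Write $L=L(w\xi)$. Suppose first that $w\not\leq_{LR}u_f$.
The Weyl denominator vanishes at $\sq^{-x_f}$ to order $\deg\pi$.
Applying the differential operator defined by $\pi$ to the Weyl character formula gives
\[
 \Omega(\sq)\,\tr_{E_\lambda}(\sq^{-x_f})
 =\sum_{v\in W}\sgn(v)\,\pi\bigl(v(\lambda+\rho)\bigr)\,
 \sq^{-(v(\lambda+\rho)\mid x_f)},
\]
where $\Omega(\sq)\neq0$ does not depend on $\lambda$.
For $\zeta=v(\lambda+\rho)/\kappa$, the number
$\Delta_\lambda-(v(\lambda+\rho)\mid x_f)$ equals $\frac\kappa2|\zeta-x_f|^2$ up to a
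constant. Moreover, $\ch V_\lambda=\sum_{v\in W}\sgn(v)\ch M(v(\lambda+\rho)/\kappa)$.
By \eqref{eq:weyl-character}, Lemma~\ref{lem:finite} and \eqref{eq:KT}, the series
$\Omega(\sq)\ch_\epsilon H_f(L)$ is therefore a multiple of
\[
 \sum_{z\in W_q}D_w(z)\,\pi(z\xi)\,\sq^{\kappa|z\xi-x_f|^2/2}.
\]
The exponent is constant on each coset $W(x_f)z$. The sum of the coefficients over this
coset is $D_w(a_zz)$, where
\[
 a_z=\sum_{v\in W(x_f)}\pi(vz\xi)\,v .
\]
The function $v\mapsto\pi(vz\xi)$ is a matrix coefficient of the self-dual representation
$\sigma_f$. So $a_z$ lies in the $\sigma_f$-isotypic component of $\CC W(x_f)$.
By \eqref{eq:isotypic} we get $D_w(a_zz)=0$. Hence $H_f(L)=0$.

Suppose now that $w\leq_{LR}u_f$, and put $I=\Ann L$. Define $y\in\Y$ by $gB=y^{-1}A$,
and put $\eta=ygx_f\in\overline A$. The stabilizer of $y^{-1}\eta$ in $W_q$ is $W_J$.
By Lemma~\ref{lem:cells}(1) and \eqref{eq:geck}, there is a $z\sim_Lw$ with
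$z_J\leq_Ru_f$. The module $L(yz\xi)$ is killed by $I$, by
Proposition~\ref{prop:left-order}(2).

Choose a strictly $J$-dominant point $\zeta\in\kappa^{-1}P$.
By \eqref{eq:tensor}, $L_\eta(yu_f\zeta)$ is a subquotient of the tensor product of
$L_\eta(yz\xi)$ with a finite-dimensional module. Lemma~\ref{lem:zhu} then shows that the
associated variety of its annihilator lies in $X_{V/I}$.

It remains to compute this variety. The real roots which vanish on the segment from $x_f$
to $0$ are the roots of $\lf^h$, and they are integral. The element $yg$ moves an initial
piece of this segment into $\overline A$. It therefore maps these roots onto the roots of a
standard Levi subalgebra $\m_0\subseteq\m_\eta$, whose Weyl group is $yW_{J_0}y^{-1}$.
Among the elements $v\in W_J$ which are shortest in $W_{J_0}v$, the longest is $u_f$.
Hence the highest weight of $L_\eta(yu_f\zeta)$ is dominant integral for $\m_0$, and no
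lower linked weight is. So $L_\eta(yu_f\zeta)$ is a generalized Verma module induced from a
finite-dimensional $\m_0$-module. The variety of its annihilator is the closure of the
Richardson orbit attached to $\m_0$.

The linear part of $yg$ lies in $W$. It conjugates $\lf$ to $\g_\eta$, and $\lf^h$ to the
image of $\m_0$. Since $f$ is even in $\lf$, it lies in the Richardson orbit of $\lf$
attached to $\lf^h$. Thus $f\in X_{V/I}$, and $H_f(L)\neq0$ by
Theorem~\ref{thm:annihilator}(2).
\end{proof}

\section{Ordinary modules attached to a non-nilpotent point}\label{sec:wakimoto}

In this section we construct infinitely many ordinary modules from a non-nilpotent point
of an associated variety. We begin with a general lemma on ideals of vertex algebras.

\begin{lemma}\label{lem:unramified}
Let $\psi:U\to Y$ be a homomorphism of vertex algebras. Let $\chi:Y\to R_Y\to\CC$ be a point
of $X_Y$ at which the induced map on cotangent spaces is surjective.
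If $I$ is an ideal of $U$ with $\chi(\psi(I))=0$, then $\chi$ vanishes on the ideal of $Y$
generated by $\psi(I)$.
\end{lemma}

\begin{proof}
Put $Y_+=\ker\chi$. For $b\in Y_+$, assign to the mode $b_{(n)}$ the degree $-2n-1$.
Let $Y^m$ be spanned by the vectors $b^1_{(n_1)}\cdots b^r_{(n_r)}\one$ with $b^i\in Y_+$,
$n_i\in\ZZ$ and total degree at least $m$. Then $Y^0=Y$.

We claim that $\chi(Y^1)=0$. Consider the commutator formula
\[
 [a_{(n)},b_{(l)}]=\sum_{j\geq0}\binom nj(a_{(j)}b)_{(n+l-j)},
\]
and write $a_{(j)}b$ as the sum of an element of $Y_+$ and a multiple of $\one$.
The first summand gives a mode of degree greater than $-2(n+l)-2$.
The second gives a scalar, which is zero unless $-2(n+l)-2=-2j\leq0$.
So a commutator shortens a product without lowering its degree.
A product of positive degree has a factor $b_{(n)}$ with $n\leq-1$, and
$\chi\circ b_{(n)}=0$ for such a factor. Moving it to the left proves the claim by induction
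on the length.

By the assumption on cotangent spaces,
\[
 Y_+=\bigl(\psi(U)\cap Y_+\bigr)+(Y_+)_{(-1)}Y_++(Y_+)_{(-2)}Y_++(Y_+)_{(-2)}\one .
\]
Let $b$ belong to one of the last three summands. By the iterate formula, $b_{(n)}$ acts on
each vector as a finite sum of products of modes of total degree $-2n$, $-2n+2$ or $-2n+1$,
respectively. All three exceed $-2n-1$. Hence $Y^m\subseteq\psi(U)+Y^{m+1}$, and so
$Y=\psi(U)+Y^m$ for every $m$.

Let $a\in I$, $c\in Y$ and $n\in\ZZ$. Write $c=\psi(v)+c'$ with $c'\in Y^{2n+2}$. Then
\[
 \psi(a)_{(n)}c\in\psi(a_{(n)}v)+Y^1\subseteq\ker\chi .
\]
The lemma follows from \eqref{eq:ideal}.
\end{proof}

\begin{proposition}\label{prop:wakimoto}
Let $I$ be an ideal of $V$, and let $x\in X_{V/I}$ be non-nilpotent.
Then there are ordinary highest-weight $V/I$-modules $M$ with $x\in X_M$ and with
arbitrarily large lowest conformal weight.
\end{proposition}

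\begin{proof}
After conjugation, the centralizer of the semisimple part of $x$ is a proper standard Levi
subalgebra $\mathfrak a$. Write $\g=\mathfrak u^-\oplus\mathfrak a\oplus\mathfrak u$, and let
$\mathfrak z$ be the center of $\mathfrak a$. The parabolic Wakimoto homomorphism
\cite[Section~6.3]{Fr} has the form
\[
 \psi:V\longrightarrow Y=\mathcal S\otimes\mathcal H\otimes V_{\mathfrak a}.
\]
Here $\mathcal S$ is the $\beta\gamma$ system on $\mathfrak u$, $\mathcal H$ is the Heisenberg
vertex algebra of $\mathfrak z$ with the nondegenerate form $\kappa(\cdot\mid\cdot)$, and
$V_{\mathfrak a}$ is a universal affine vertex algebra of $[\mathfrak a,\mathfrak a]$.
The induced map $X_Y\to\g$ is the moment map
\[
 \exp(\mathfrak u)\times(\mathfrak a\oplus\mathfrak u^-)\longrightarrow\g,
 \qquad(n,b)\longmapsto\operatorname{Ad}(n)b .
\]
It is \'etale at $\chi=(1,x)$, because $\ad x$ is invertible on $\mathfrak u$.
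By Lemma~\ref{lem:unramified}, $\chi$ vanishes on the ideal generated by $\psi(I)$.
Since $\mathcal S\otimes\mathcal H$ is simple, this ideal is
$\mathcal S\otimes\mathcal H\otimes I_{\mathfrak a}$ for an ideal $I_{\mathfrak a}$ of
$V_{\mathfrak a}$.

Let $\lambda\in P$ be a dominant weight orthogonal to the roots of $\mathfrak a$, and let
$\mathcal H_\lambda$ be the Fock module. Then
\[
 Y_\lambda=\mathcal S\otimes\mathcal H_\lambda\otimes V_{\mathfrak a}/I_{\mathfrak a}
\]
is a $V/I$-module. Its degree-zero space is the dual of the scalar generalized Verma module
of highest weight $\lambda$. The tensor product $v_\lambda$ of the highest-weight vectors
generates the socle $E_\lambda$ of this $\g$-module. So $M=U(\gh)v_\lambda$ is a quotient of
$V_\lambda$.

Identify $\mathcal H_\lambda$ with $\mathcal H$ as a module over the creation operators.
Then $\chi$ becomes a functional $\chi_\lambda$ on $Y_\lambda$ with
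$\chi_\lambda(v_\lambda)=1$. It satisfies
\[
 \chi_\lambda\circ b_{(-1)}=\chi(b)\chi_\lambda,\qquad
 \chi_\lambda\circ b_{(-n)}=0\quad(n\geq2)
\]
for the strong generators $b$ of $Y$. These identities are preserved by derivatives and
normally ordered products, so they hold for all $b\in Y$. Restricting $\chi_\lambda$ to $M$
shows that $x\in X_M$. As $\mathfrak a\neq\g$, we can make $\Delta_\lambda$ arbitrarily large.
\end{proof}

\section{The associated variety of \texorpdfstring{$\W_k(\g,f)$}{Wk(g,f)}}
\label{sec:proof}

We now combine the preceding results to prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:integer}.

\subsection{The classification}

Let $L_f$ be the module of Theorem~\ref{thm:simple}, and put $\bc=\bc(L_f)$.

\begin{proposition}\label{prop:meet}
Every simple ordinary module $L$ with $H_f(L)\neq0$ satisfies $\bc(L)\leq\bc$.
The cell $\bc$ is the greatest two-sided cell below both $\bc_k$ and $\bc_f$.
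\end{proposition}

\begin{proof}
If $H_f(L)\neq0$, then $H_f(V/\Ann L)\neq0$. Hence $\Ann L\subseteq I_f=\Ann L_f$, and
Theorem~\ref{thm:annihilator}(1) gives $\bc(L)\leq\bc$.

We have $\bc\leq\bc_f$ by Theorem~\ref{thm:nonvanishing}. Since $L_f$ is a subquotient of
$M(\rho/\kappa)$, it has the form $L(w\xi_0)$. The labels for $\xi_0$ are exactly the elements
$w\leq_Lu_k$. Thus $\bc\leq\bc_k$.

Let $\bc'$ be a cell below $\bc_k$ and $\bc_f$. Lemma~\ref{lem:cells}(1), applied to inverses,
gives an element $w'\in\bc'$ with $w'\leq_Lu_k$. By Lemma~\ref{lem:cells}(2), we may take $w'$
shortest in $Ww'$. Then $L(w'\xi_0)$ is ordinary, and its reduction is nonzero by
Theorem~\ref{thm:nonvanishing}. The first assertion gives $\bc'\leq\bc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:arakawa} and~\ref{thm:simple},
\[
 X_{\W_k}=X_{V/I_f}\cap S_f .
\]
If $\kappa\notin\QQ_{>0}$, then $I_f=0$ and $X_{\W_k}=S_f\not\subseteq\N$.
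Let $\kappa\in\QQ_{>0}$. By Proposition~\ref{prop:meet}, the orbit $\Oc$ exists and corresponds
to $\bc$. For nilpotent $f'$, Theorems~\ref{thm:annihilator}(2) and~\ref{thm:nonvanishing} give
\[
 f'\in X_{V/I_f}\iff H_{f'}(L_f)\neq0\iff\bc\leq\bc_{f'}.
\]
This proves (1).

Suppose that $\bc$ is finite. Let $L$ be a simple ordinary $V/I_f$-module with $H_f(L)\neq0$.
Then $\bc(L)=\bc$ by Theorem~\ref{thm:annihilator}(1) and Proposition~\ref{prop:meet}.
Since $\overline{A_q}\cap\kappa^{-1}P$ is finite, there are only finitely many such $L$.
Assume that $X_{\W_k}$ contains a non-nilpotent point $x$. Proposition~\ref{prop:wakimoto} gives
ordinary $V/I_f$-modules $M$ with $x\in X_M\cap S_f$ and with arbitrarily large lowest conformal
weight. By Theorem~\ref{thm:arakawa} and Lemma~\ref{lem:finite}, each of them has a simple
subquotient $L$ with $H_f(L)\neq0$. This is a contradiction. Hence $X_{\W_k}\subseteq\N$, and
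$\W_k$ is quasi-lisse.

Suppose that $\bc$ is infinite, and write $L_f=L(w\xi_0)$. By Lemma~\ref{lem:cells}(3), there are
infinitely many $z$ with $z\sim_Lw$ and $z\sim_Rw$. These elements have the same left and right
descents as $w$. So the modules $L(z\xi_0)$ are ordinary and pairwise non-isomorphic.
They are killed by $I_f$, by Proposition~\ref{prop:left-order}(2).
By Theorem~\ref{thm:nonvanishing}, their reductions are nonzero ordinary $\W_k$-modules.
The lowest conformal weights of these reductions are unbounded, by Lemma~\ref{lem:finite}.
Thus $\W_k$ has infinitely many simple ordinary modules. A quasi-lisse conformal vertex algebra
has only finitely many \cite[Theorem~4.1]{AK}. This proves (2).

Finally, $S_f$ meets a nilpotent orbit $\OO$ if and only if $\OO_f\leq\OO$, and
$S_f\cap\OO_f=\{f\}$. Hence $S_f\cap\N_q(\Oc)=\{f\}$ if and only if $\OO_f$ is maximal in
$\N_q(\Oc)$. Together with (2), this proves (3).
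\end{proof}

\subsection{Integer levels}

We use the following properties of the duality $d$ \cite[Appendix]{BV}.
It reverses the closure order, and $d(d(\OO))\geq\OO$, with equality for special orbits.
Distinguished orbits are special. If $f$ lies in a Levi subalgebra $\lf$, then $d(\OO_f)$ is
induced from the dual of the orbit of $f$ in $\lf$.

\begin{proof}[Proof of Corollary~\ref{cor:integer}]
Here $q=1$, so $W(x_f)$ maps isomorphically onto the Weyl group of $\lf$.
The representation $\sigma_f$ is the Springer representation of the Richardson orbit of $f$ in
$\lf$, and $\tau_f$ is that of the dual orbit. Truncated induction corresponds to induction of
orbits. So \eqref{eq:springer} gives $\Oc_f=d(\OO_f)$. It follows that
\[
 \N_1(\Oc)=\{f':\Oc\leq d(\OO_{f'})\}=\overline{d(\Oc)}.
\]
For $k\geq0$ the point $\rho/\kappa$ lies in the open alcove $A$, so $\Oc_k$ is regular.
The orbit in Theorem~\ref{thm:main} is therefore $d(\OO_f)$. This proves the assertion on
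quasi-lisse algebras. It also shows that $\W_k$ is $C_2$-cofinite if and only if $d(\OO_f)$ is
distinguished and $\OO_f=d(d(\OO_f))$. Since distinguished orbits are special, this is the stated
condition.
\end{proof}

In type $A$ only $f=0$ occurs. For $\mathfrak{so}_{2n+1}$ the families are indexed by the
partitions of $2n$ into distinct even parts. For $\mathfrak{sp}_{2n}$ and $\mathfrak{so}_{2n}$ they
are indexed by the partitions of $2n+1$ and $2n$, respectively, into distinct odd parts.
The exceptional types are listed in Table~\ref{tab:integer}.

\begin{table}[htbp]
\centering
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|l}
$\g$ & $\OO_f$\\ \hline
$G_2$ & $0$, $G_2(a_1)$\\
$F_4$ & $0$, $\widetilde A_1$, $A_1+\widetilde A_1$, $F_4(a_3)$\\
$E_6$ & $0$, $A_1$, $A_2$\\
$E_7$ & $0$, $A_1$, $2A_1$, $A_2$, $A_2+2A_1$, $D_4(a_1)$\\
$E_8$ & $0$, $A_1$, $2A_1$, $A_2$, $A_2+A_1$, $A_2+2A_1$, $2A_2$,\\
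      & $D_4(a_1)$, $D_4(a_1)+A_1$, $D_4(a_1)+A_2$, $E_8(a_7)$
\end{tabular}
\caption{The orbits for which $\W_k(\g,f)$ is $C_2$-cofinite at the levels $k\in\ZZ_{\geq0}$.}
\label{tab:integer}
\end{table}

\subsection{The \texorpdfstring{$W$}{W}-algebras of type \texorpdfstring{$D_4$}{D4}}
\label{subsec:examples}

For simply-laced $\g$, let $\OO(m)$ be the dense orbit in $\{x\in\N:(\ad x)^{2m}=0\}$.
By \cite[Theorem~4.2.1]{SYZ1}, we have $\Oc_k=\OO(p)$. The same theorem gives $\Oc_f=\OO(q)$ for
principal $f$, so that $\Oc=\OO(\min(p,q))$ in that case.

\begin{corollary}\label{cor:D4}
Let $k\neq-6$. The algebra $\W_k(D_4,f)$ is $C_2$-cofinite if and only if $k+6=p/q$ with $p,q$
coprime positive integers, and the partition of $f$ appears in the following table in the column of
$q$ and in a row whose condition on $p$ holds.
\[
\begin{array}{c|ccccc}
 & q=1 & q=2 & q=3 & q=4,5 & q\geq6\\ \hline
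 p\geq6 & (1^8) & (3,2^2,1) & (3^2,1^2) & (5,3) & (7,1)\\
 p\geq4 & (2^2,1^4) & (3^2,1^2) & (5,3) & (7,1) & (7,1)
\end{array}
\]
\end{corollary}

\begin{proof}
The distinguished orbits are the two largest ones, $(7,1)$ and $(5,3)$.
We have $\OO(p)=(7,1)$ for $p\geq6$, $\OO(p)=(5,3)$ for $p=4,5$, and $\OO(p)<(5,3)$ otherwise.
By Theorem~\ref{thm:main}, it suffices to show that the two rows list the dense orbits of
$\N_q(7,1)$ and $\N_q(5,3)$. Both sets are closed. Indeed, for large $p$ every cell contains the
label of a simple ordinary module, and Theorem~\ref{thm:nonvanishing} applies.

The first set is the variety of an admissible affine vertex algebra, which is $\overline{\OO(q)}$
by \cite{A15}. The second consists of the $f$ for which $u_f$ has a unique reduced expression.
For $q=1$ it is the closure of $d(5,3)=(2^2,1^4)$. For $q=2$, the element $u_f$ is a generator for
$(3^2,1^2)$. It is a product of two commuting generators for each of the three orbits covering
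$(3^2,1^2)$. For $q=3$ and the orbit $(5,3)$, the pair $(W_J,W_{J_0})$ has type $(A_2,A_1)$, so $u_f$
has a unique reduced expression. For $q=3$ and $(7,1)$, it is a product of three commuting
generators. For $q\geq4$ and $(7,1)$, it has length at most one.
\end{proof}

The first row consists of the exceptional $W$-algebras. The second row begins with the minimal
$W$-algebras of \cite{AM18}. It contains the non-rational algebra of Adamovi\'c and Vukorepa
\cite{AV} at $(p,q)=(4,7)$.

\end{document}
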